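\documentclass{article}
\usepackage{amsmath, amssymb, amsthm, hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}{Remark}[section]

\newcommand{\M}{\mathcal{M}}
\newcommand{\barM}{\overline{\mathcal{M}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\sys}{\operatorname{sys}}

\title{Coarse density of analytic subvarieties of $\M_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dozier and Sapir proved that no proper algebraic subvariety of the moduli space $\M_g$ is coarsely dense. We determine exactly in which dimensions ``algebraic'' can be weakened to ``analytic'': there is a coarsely dense closed analytic subvariety of pure dimension $d<3g-3$ if and only if $d\le 2g-2$. The main step is to show that every closed analytic subvariety of $\M_g$ of pure dimension at least $2g-1$ is algebraic. We also show that a proper algebraic subvariety of dimension $d$ misses some point of the Teichm\"uller ball of radius $R$ by $R/(2d+1)-O(1)$, and that this is optimal.
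\end{abstract}

\section{Introduction}

Fix $g\ge2$, and let $d_T$ be the Teichm\"uller metric on the moduli space $\M_g$, normalized as one half of the logarithm of the least dilatation. A subset is \emph{$K$-dense} if its closed $K$-neighborhood is all of $\M_g$, and \emph{coarsely dense} if it is $K$-dense for some $K$. Dozier and Sapir \cite{DS} proved that the only coarsely dense algebraic subvariety of $\M_g$ is $\M_g$ itself. Here we remove the assumption of algebraicity in every dimension where it can be removed. An \emph{analytic subvariety} will mean a closed complex analytic subset of $\M_g$. It may have infinitely many components, and nothing is assumed about its behavior at infinity.

\begin{thm}\label{thm:main}
Let $g\ge 2$.
\begin{enumerate}
\item Let $V\subset\M_g$ be an analytic subvariety whose irreducible components all have dimension at least $2g-1$. Then $V$ is coarsely dense iff $V=\M_g$.
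\item For every $0\le d\le 2g-2$ and every $\epsilon>0$, there is an $\epsilon$-dense analytic subvariety of $\M_g$ of pure dimension $d$.
\end{enumerate}
\end{thm}

The argument of \cite{DS} needs an equation for $V$ that is holomorphic at a boundary point of the Deligne--Mumford compactification $\barM_g$. An analytic subvariety need not satisfy one, since it may be essentially singular along the boundary. We show that in high dimensions the global geometry of the boundary rules this out. In other words, Chow's theorem holds in this range even though $\M_g$ is not compact.

\begin{thm}\label{thm:chow}
An analytic subvariety of $\M_g$ whose irreducible components all have dimension at least $2g-1$ is algebraic. Moreover, there is a compact subset of $\M_g$ that meets every non-empty such subvariety.
\end{thm}

For hypersurfaces in genus $g\ge3$, algebraicity is classical: the boundary of the Satake compactification has dimension $3g-5$, so the theorems of Remmert--Stein and Chow apply. That argument stops at codimension one, and we know of no earlier result beyond it. Theorem \ref{thm:chow} reaches codimension $g-2$.

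\paragraph{Affine subvarieties.}
The hyperelliptic locus is a closed affine subvariety of dimension $2g-1$. Theorem \ref{thm:chow} shows that there is none of larger dimension.

\begin{cor}
Every holomorphic function on an irreducible analytic subvariety $V\subset\M_g$ of dimension at least $2g$ is constant. Hence the largest dimension of a closed affine (or Stein) subvariety of $\M_g$ is $2g-1$.
\end{cor}

\begin{proof}
Suppose $f$ is non-constant. Its non-empty fibers have pure dimension at least $2g-1$, so they all meet the compact set $K$ of Theorem \ref{thm:chow}. Thus $f(V)=f(V\cap K)$ is compact, contradicting the maximum principle.
\end{proof}

\begin{rmk}
Theorem \ref{thm:chow} is sharp even for irreducible subvarieties. The hypersurface $z_2=e^{z_1}$ in $\M_{0,2g+2}\subset\C^{2g-1}$ is Zariski dense. So its image under the finite map onto the hyperelliptic locus is irreducible, of dimension $2g-2$, and not algebraic. The \emph{coarsely dense} examples in Theorem \ref{thm:main}(2) have infinitely many components, and we do not decide whether they can be taken to be irreducible.
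\end{rmk}

\paragraph{The rate at which density fails.}
For algebraic subvarieties of any dimension, the theorem of \cite{DS} has an optimal quantitative form. Fix $X_0\in\M_g$, and for non-empty $V$ set
\[
D_V(R)=\max\{d_T(Y,V): d_T(X_0,Y)\le R\}.
\]
The result of \cite{DS} is that $D_V$ is unbounded when $V\neq\M_g$.

\begin{thm}\label{thm:rate}
Up to finite Hausdorff distance, $\M_g$ has only finitely many algebraic subvarieties. If $V$ is one of dimension $d<3g-3$, then there is a $C$ such that for all $R\ge0$,
\[
D_V(R)\ge \frac{R}{2d+1}-C .
\]
For each $0\le d<3g-3$, some algebraic subvariety of dimension $d$ has $D_V(R)=R/(2d+1)+O(1)$.
\end{thm}

By Theorem \ref{thm:chow}, this also applies to the analytic subvarieties in Theorem \ref{thm:main}(1).

\paragraph{The Thurston metric.}
Theorem \ref{thm:main} holds for the asymmetric Thurston metric $d_{Th}$ as well, whether one measures distance to $V$ or from $V$. Part (1) follows from Theorem \ref{thm:chow}, because proper algebraic subvarieties are not coarsely dense in either sense \cite{DS}. Part (2) follows from $d_{Th}\le 2d_T$, which is Proposition \ref{prop:metric}(1) below.

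\section{The boundary of moduli space}\label{sec:boundary}

Our reference for this section is \cite{ACG}. The space $\barM_g$ is a compact complex orbifold whose underlying variety is projective. Smoothness of functions and positivity of forms are always understood in orbifold charts. Put $N=3g-3$. A curve with $k$ nodes has a chart with coordinates $t_1,\dots,t_N$ in which $t_i=0$, for $i\le k$, is the locus where the $i$th node persists. The boundary $\Delta=\barM_g-\M_g$ is then $t_1\cdots t_k=0$. We write $\delta$ for its line bundle, and we write line bundles additively.

A \emph{boundary stratum} $S$ is the set of singular stable curves with a given dual graph $\Gamma$. In a chart centered on $S$, it is the submanifold $t_1=\dots=t_k=0$. Suppose the vertex $v$ of $\Gamma$ has genus $h_v$ and valence $n_v\geq 1$. The gluing map
\[
\xi:\prod_v\barM_{h_v,n_v}\to\barM_g
\]
is finite with image $\bar S$. It identifies $S$ with $\big(\prod_v\M_{h_v,n_v}\big)/\operatorname{Aut}\Gamma$, and it sends the boundary of the product to $\bar S-S$.

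\paragraph{Weights.}
Define the \emph{weight} of a stable curve $X$ by
\[
w(X)=\sum (2h-1),
\]
summing over those components of the normalization whose genus $h$ is positive. Let $\M^{rt}_{h,n}\subset\barM_{h,n}$ be the open set of curves with \emph{rational tails}, meaning those with a smooth component of genus $h$. In particular $\M^{rt}_{0,n}=\barM_{0,n}$.

\begin{lemma}\label{lem:weight}
Every boundary stratum $S$ has $0\le w(S)\le 2g-2$. We have $w\le w(S)$ on $\bar S$, and $w(\xi(x))=w(S)$ iff $x\in\prod_v\M^{rt}_{h_v,n_v}$.
\end{lemma}

\begin{proof}
Pinch one curve in a component of the normalization, of genus $h$. If the curve is non-separating, the contribution $2h-1$ drops to $\max(2h-3,0)$. If it separates into two pieces of positive genus, the contribution drops to $2h-2$. Otherwise it cuts off a piece of genus zero, and the weight is unchanged. A smooth curve has weight $2g-1$, and the last case cannot occur for the first pinch.
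\end{proof}

The number $2g-1-w$ appears in work of Biringer--Vlamis \cite{BV} as the height of a compression body. That $2g-1$ layers should suffice is suggested by Harer's theorem that the curve complex has the homotopy type of a complex of dimension $2g-2$ \cite{Harer}.

\paragraph{Line bundles.}
On $\barM_{h,n}$ let $\psi_i$ be the cotangent line at the $i$th marked point, let $\delta$ again be the total boundary, and put $L_{h,n}=\sum_i\psi_i-\delta$. The normal line to a branch of $\Delta$ is the tensor product of the two tangent lines at the node. This gives the standard formula
\begin{equation}\label{eq:pullback}
\xi^*(-\delta)=\sum_v L_{h_v,n_v}.
\end{equation}
For $h\ge1$, let $\pi_i:\M^{rt}_{h,n}\to\M_{h,1}$ forget all points but the $i$th. For $|I|\ge2$, let $\delta_I$ be the divisor where a node cuts off a rational tail carrying exactly the points in $I$. Then $\psi_i=\pi_i^*\psi+\sum_{I\ni i}\delta_I$ on $\M_{h,n}^{rt}$. For $h=0$ we have $\sum_i\psi_i=\sum_{j}\frac{j(n-j)}{n-1}B_j$, where $B_j$ is the sum of the boundary divisors with $j$ points on one side, $2\le j\le n/2$. (See \cite[Chapters XIII and XVII]{ACG} for these formulas.) So, as $\Q$-line bundles on $\M^{rt}_{h,n}$,
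\begin{equation}\label{eq:L}
L_{h,n}=
\begin{cases}
\displaystyle\sum_i\pi_i^*\psi+\sum_{|I|\ge2}(|I|-1)\,\delta_I & h\ge1,\\[3ex]
\displaystyle\sum_{2\le j\le n/2}\frac{(j-1)(n-j-1)}{n-1}\,B_j & h=0.
\end{cases}
\end{equation}
What matters is that every boundary coefficient here is strictly positive.

We put $dd^c=\frac{i}{\pi}\partial\bar\partial$. The curvature form of a Hermitian line bundle is $-dd^c\log\|\sigma\|$, for a local holomorphic frame $\sigma$.

\begin{prop}[Wolpert \cite{Wolpert86}; see also {\cite[Main Theorem]{Schumacher}}]\label{prop:wolpert}
For $h\ge2$, the hyperbolic metrics on the fibers of the universal curve $\M_{h,1}\to\M_h$ induce a Hermitian metric on $\psi$ with strictly positive curvature form.
\end{prop}

\paragraph{Hyperbolic lengths.}
We will also use three known estimates.

\begin{prop}\label{prop:metric}
Let $\T_g$ be Teichm\"uller space, and let $\ell$ denote hyperbolic length.
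\begin{enumerate}
\item For $X,Y\in\T_g$ and any essential simple closed curve $\alpha$, we have $\ell_Y(\alpha)\le e^{2d_T(X,Y)}\ell_X(\alpha)$.
\item Suppose the curves $\alpha_i$ of a pants decomposition have length at most $b$ on both $X$ and $Y$. Then the distance between the images of $X$ and $Y$ in $\M_g$ is at most
$\frac12\max_i\big|\log\frac{\ell_X(\alpha_i)}{\ell_Y(\alpha_i)}\big|+C(b,g)$.
\item In a small chart about a curve with $k$ nodes, complete the pinching curves $\alpha_1,\dots,\alpha_k$ to a pants decomposition. Then, up to bounded factors, $\ell(\alpha_i)$ is $1/\log(1/|t_i|)$ for $i\le k$ and is $1$ for $i>k$.
\end{enumerate}
\end{prop}

The first is Wolpert's lemma \cite[Lemma 12.5]{Primer}. The second is the form that Minsky's product regions theorem \cite{Minsky} takes in moduli space, where twists can be taken to be bounded; see \cite{FarbMasur}. For the third, see \cite[p.~71]{Wolpert10} and \cite{HK}.

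\section{Proof of algebraicity}

In this section we prove Theorem \ref{thm:chow}. Part (1) of Theorem \ref{thm:main} follows from it together with either \cite{DS} or Theorem \ref{thm:rate}.

\subsection{Idea of proof}
There are three steps.
\begin{enumerate}
\item On each boundary stratum, $-\delta$ has a metric of positive curvature. By (\ref{eq:L}), its potential can be made to tend to $-\infty$ at the adjacent strata of the same weight.
\item We glue these potentials. Within one weight it is enough to take maxima, which preserves plurisubharmonicity. Passing to the next weight costs one minimum. There are $2g-1$ weights, so we obtain a function $\rho$ on $\M_g$ that tends to $-\infty$ at the boundary, and behaves there like a minimum of $2g-1$ strictly plurisubharmonic functions.
\item Such a minimum has no local maximum on a variety $V$ of dimension at least $2g-1$. So polynomials on $V$, weighted by powers of $e^\rho$, attain their maxima in a fixed compact set. The Schwarz lemma then bounds the Hilbert function of the Zariski closure of $V$.
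\end{enumerate}
The count in step 3 is Siegel's method, which was adapted to pseudoconcave spaces by Andreotti and Grauert \cite{AG,Andreotti}; see \cite[\S10.2]{Bost} for a proof of Chow's theorem along these lines. Minima of plurisubharmonic functions belong to the theory of $q$-plurisubharmonic functions \cite{Slodkowski}. Mondello \cite{Mondello} thickened a different stratification to study the opposite property, the partial convexity of $\M_g$.

\subsection{Proof}

Fix a projective embedding of the variety underlying $\barM_g$, and let $\omega_{FS}$ be the pullback of the Fubini--Study form. For a homogeneous polynomial $P$ of degree $k$, put $\|P\|(x)=|P(x)|/|x|^k$. Thus $dd^c\log\|P\|=-k\omega_{FS}$ where $P\ne0$. Fix a smooth positive $(1,1)$-form $\omega>\omega_{FS}$ on the orbifold $\barM_g$. Finally, fix a smooth Hermitian metric on $-\delta$, with curvature form $\theta$.

\paragraph{Step 1: a potential on each stratum.}

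\begin{lemma}\label{lem:stratum}
On each boundary stratum $S$ there is a smooth function $\phi$ with the following properties.
\begin{enumerate}
\item $\theta|_S+dd^c\phi>0$.
\item $\phi$ tends to $-\infty$ at every point of $\bar S-S$ of weight $w(S)$.
\item Every compact subset of $S$ has a neighborhood $O$ in $\barM_g$ to which $\phi|_{S\cap O}$ extends smoothly, with $\theta+dd^c\phi\ge\epsilon\omega$ on $O$ for some $\epsilon>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
First consider one factor $\barM_{h,n}$. Give $L_{h,n}$ a smooth metric, with curvature $\theta'$. We will find a smooth $\phi'$ on $\M_{h,n}$ with $\theta'+dd^c\phi'>0$ that tends to $-\infty$ at every point of $\M^{rt}_{h,n}-\M_{h,n}$.

By (\ref{eq:L}), on $\M^{rt}_{h,n}$ we have $L_{h,n}=A+E$, where $E$ is an effective $\Q$-divisor whose support is all of $\M^{rt}_{h,n}-\M_{h,n}$. Here $A=\sum_i\pi_i^*\psi$ if $h\ge2$. If $h\le1$ then $A=0$, since $12\psi=0$ on $\M_{1,1}$. Give $A$ the metric from Proposition \ref{prop:wolpert} in the first case and the trivial metric in the second, and call its curvature $\theta_A$. This determines a metric on $E=L_{h,n}-A$. Let $\phi_0$ be the logarithm of the norm of the canonical section of $E$. Then $\phi_0\to-\infty$ along $E$, and on $\M_{h,n}$ we have
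\[
\theta'+dd^c\phi_0=\theta_A .
\]
If $h\ge2$, then $(\pi_1,\dots,\pi_n)$ is an immersion on $\M_{h,n}$. So $\theta_A>0$ there, and we take $\phi'=\phi_0$.

If $h\le1$, then $\M_{h,n}$ is the orbifold quotient of a smooth affine variety in some $\C^q$ by a finite group $G$ (for $h=1$, use level $3$ structures). The function $\tau(z)=\sum_{\gamma\in G}\log(1+|\gamma z|^2)$ descends to a strictly plurisubharmonic function on $\M_{h,n}$. Each coordinate of $z$ satisfies a monic equation whose coefficients are regular on $\M_{h,n}$, and these have poles of bounded order along $E$. Hence $\tau+p\phi_0$ is locally bounded above near $E$ for some $p>0$. We take $\phi'=\phi_0+\tau/2p$.

Now add the functions $\phi'$ over the vertices of $\Gamma$. By (\ref{eq:pullback}), $\xi^*\theta$ differs from the sum of the forms $\theta'$ by $dd^c$ of a smooth function on the compact orbifold $\prod_v\barM_{h_v,n_v}$. Correct the sum by this bounded function and average over $\operatorname{Aut}\Gamma$. The result descends to a function $\phi$ on $S$ satisfying (1). It satisfies (2) by Lemma \ref{lem:weight}, since $\xi$ is proper.

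For (3), use a partition of unity to extend $\phi$ smoothly near the compact set. Use it also to patch the local functions $|t_1|^2+\dots+|t_k|^2$, averaged over the orbifold groups, into a function $\sigma$ vanishing on $S$. At points of $S$, the form $dd^c\sigma$ is semipositive with kernel $TS$. So adding a large multiple of $\sigma$ to $\phi$ makes $\theta+dd^c\phi$ positive in all directions along the compact set, and hence at least $\epsilon\omega$ near it.
\end{proof}

\paragraph{Step 2: gluing.}

\begin{defn}
A continuous real function $u$ on an open subset of $\barM_g$ is \emph{$k$-positive} if there is an $\epsilon>0$ with the following property. Near each point $x$ of the domain there are smooth functions $u_1,\dots,u_k$ with $\theta+dd^cu_i\ge\epsilon\omega$, such that $u\ge\min_iu_i$ near $x$, with equality at $x$.
\end{defn}

The following facts are immediate from the definition.
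\begin{itemize}
\item A $k$-positive function is $(k+1)$-positive.
\item The maximum of two $k$-positive functions is $k$-positive.
\item The minimum of a $k$-positive and a $1$-positive function is $(k+1)$-positive.
\item A $k$-positive function remains so after adding a constant, or a sufficiently small positive multiple of a smooth $\eta$ with $dd^c\eta\ge-C\omega$.
\item A function that agrees near each point with one of a finite list of $k$-positive functions is $k$-positive.
\end{itemize}

\begin{prop}\label{prop:glue}
There is a $(2g-1)$-positive function on a neighborhood of $\Delta$.
\end{prop}

\begin{proof}
List the boundary strata as $S_1,S_2,\dots$ by increasing weight, and within each weight by decreasing number of nodes. By Lemma \ref{lem:weight}, each $Y_j=S_1\cup\dots\cup S_j$ is a closed subvariety. We show by induction that there is a $(w(S_j)+1)$-positive function near $Y_j$. This suffices, since all weights are at most $2g-2$.

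Write $S=S_j$, $w=w(S)$ and $Y=Y_{j-1}$, so that $\bar S-S\subset Y$. Let $Z\subset Y$ be the union of the boundary strata of weight less than $w$. By induction we have a $(w+1)$-positive function $a$ near $Y$ and a $w$-positive function $b$ near $Z$. (If $Z$ or $Y$ is empty, take its neighborhoods below to be empty and ignore the corresponding function.) Let $\phi$ be given by Lemma \ref{lem:stratum}.

\emph{First we make the potential tend to $-\infty$ on all of $\bar S-S$.}
Cut out $Z$ by homogeneous polynomials $P_i$ of a common degree, and put $\eta=\log\sum\|P_i\|^2$. Then $dd^c\eta\ge-C\omega$ off $Z$. After adding a small multiple of $\eta$, we may assume that $b$ is $w$-positive off $Z$ and tends to $-\infty$ at $Z$.

Choose an open $U\supset Z$ with closure in the original domain of $b$. The compact set $\partial U\cap\bar S$ misses $Z$, so $\phi$ is bounded above on $\partial U\cap S$ by Lemma \ref{lem:stratum}(2). Add a constant to $b$ so that
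\begin{equation}\label{eq:g1}
\phi<b\quad\text{on }\partial U\cap S .
\end{equation}
Then
\begin{equation}\label{eq:chi}
\chi=\begin{cases}\min(\phi,b)&\text{in }U,\\ \phi&\text{outside }U\end{cases}
\end{equation}
is a continuous function on $S$. We have $\chi\le\phi$ everywhere and $\chi\le b$ near $Z$. So $\chi$ tends to $-\infty$ at every point of $\bar S-S$.

\emph{Next we compare $\chi$ with $a$.}
Choose an open $W\supset Y$ with closure in the domain of $a$. The set $\partial W\cap\bar S$ is a compact subset of $S$. So we can subtract a constant from $a$ to get
\begin{equation}\label{eq:g2}
a<\chi\quad\text{on }\partial W\cap S .
\end{equation}
The set $\{x\in S\cap\overline W:\chi(x)\ge a(x)\}$ is compact, because $\chi\to-\infty$ at $\bar S-S$. Choose an open $W'\supset Y$ whose closure lies in $W$ and misses this set. Then
\begin{equation}\label{eq:g3}
\chi<a\quad\text{on }\partial W'\cap S .
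\end{equation}

\emph{Finally we thicken.}
The set $F=\bar S-W'$ is a compact subset of $S$. By Lemma \ref{lem:stratum}(3), $\phi$ extends to a $1$-positive function on a neighborhood $O$ of $F$, which we take disjoint from $Y$. Delete from $O$ the relatively closed set $\partial U\cap\{\phi\ge b\}$, which misses $F$ by (\ref{eq:g1}). Now (\ref{eq:chi}) defines a $(w+1)$-positive function $\chi$ on $O$. Delete also $\partial W\cap\{a\ge\chi\}$ and $\partial W'\cap\{\chi\ge a\}$, which miss $F$ by (\ref{eq:g2}) and (\ref{eq:g3}). On the neighborhood $W'\cup O$ of $Y_j$, define
\[
u=\begin{cases}
a&\text{on }W',\\
\max(a,\chi)&\text{on }O\cap(W-W'),\\
\chi&\text{on }O-W .
\end{cases}
\]
We have $u=a$ near $O\cap\partial W'$, and $u=\chi$ near $O\cap\partial W$. So near every point, $u$ agrees with one of $a$, $\chi$ and $\max(a,\chi)$. Hence $u$ is $(w+1)$-positive.
\end{proof}

\begin{cor}\label{cor:rho}
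There are a compact set $K\subset\M_g$ and a continuous function $\rho:\M_g\to\R$, tending to $-\infty$ at $\Delta$, with the following property. Near each $x\in\M_g-K$ there are smooth functions $\rho_1,\dots,\rho_{2g-1}$ with $dd^c\rho_i>\omega_{FS}$, such that $\rho\ge\min_i\rho_i$ near $x$, with equality at $x$.
\end{cor}

\begin{proof}
Let $s$ be the canonical section of $\delta$, and give $\delta$ the dual metric. Then $\log\|s\|\to-\infty$ at $\Delta$, and $dd^c\log\|s\|=\theta$ on $\M_g$. Take $u$ from Proposition \ref{prop:glue}, with its constant $\epsilon$. Multiply $u$ by a cutoff function equal to $1$ near $\Delta$, so that it is continuous on all of $\barM_g$. Then $\rho=(u+\log\|s\|)/\epsilon$ has the required properties.
\end{proof}

\paragraph{Step 3: the maximum principle.}

\begin{lemma}\label{lem:max}
Let $u_1,\dots,u_m$ be smooth and strictly plurisubharmonic near $0\in\C^N$, and let $V$ be an analytic set of dimension at least $m$ at $0$. Then the restriction of $\min_iu_i$ to $V$ does not have a local maximum at $0$.
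\end{lemma}

\begin{proof}
By Taylor's theorem there are holomorphic polynomials $Q_i$ with $Q_i(0)=0$, and a $c>0$, such that near $0$,
\[
u_i(z)\ge u_i(0)+\operatorname{Re}Q_i(z)+c|z|^2 .
\]
The set $V\cap\{Q_1=\dots=Q_m\}$ has positive dimension at $0$, so it contains a non-constant holomorphic disc $\gamma$ with $\gamma(0)=0$. The harmonic function $\operatorname{Re}Q_1\circ\gamma$ is non-negative somewhere on each small circle about $0$. This gives points $z\in V$ arbitrarily near $0$ with $u_i(z)>u_i(0)$ for every $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chow}]
Take $K$ and $\rho$ from Corollary \ref{cor:rho}. Suppose first that $V$ is irreducible, of dimension $d\ge2g-1$. For a homogeneous polynomial $P$ of degree $k\ge1$, put
\[
M(P)=\sup_V\|P\|e^{k\rho}.
\]
Suppose $P$ does not vanish identically on $V$. Since $V$ is closed, $\|P\|$ is bounded and $\rho\to-\infty$, the supremum is attained at some $x\in V$ with $P(x)\ne0$.

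We claim that $x\in K$. If not, the $2g-1$ functions $\log\|P\|+k\rho_i$ are strictly plurisubharmonic near $x$. Their minimum is at most $\log\|P\|+k\rho$, with equality at $x$, so it has a local maximum on $V$ at $x$. Lifting to an orbifold chart, this contradicts Lemma \ref{lem:max}. The claim follows, and in particular $V$ meets $K$.

Now resolve the singularities of $V$, and cover the compact preimage of $V\cap K$ by small coordinate balls. This gives maps $f_1,\dots,f_J$ into $V$, holomorphic near the closed unit ball $B\subset\C^d$, such that the sets $f_j(\frac12B)$ cover $V\cap K$. We may assume that each $f_j$ has a nowhere zero holomorphic lift $F_j$ to homogeneous coordinates. Choose $C>1$ with $C^{-1}\le e^{\rho\circ f_j}/|F_j|\le C$ on $B$ for all $j$.

Suppose that every $P\circ F_j$ vanishes to order at least $m$ at $0$. By the claim and the Schwarz lemma,
\[
M(P)\le C^k\max_j\sup_{\frac12B}|P\circ F_j|\le 2^{-m}C^k\max_j\sup_{B}|P\circ F_j|\le 2^{-m}C^{2k}M(P).
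\]
For $m=\lfloor2k\log_2C\rfloor+1$, this forces $P$ to vanish on $V$. The vanishing to order $m$ amounts to at most $Jm^d=O(k^d)$ linear conditions on $P$. So the Zariski closure $V'$ of $V$ has Hilbert function $O(k^d)$, and $\dim V'\le d$.

The variety $V'\cap\M_g$ is irreducible because $V$ is, and hence it is also irreducible as an analytic space. It contains $V$ as a closed analytic subset of the same dimension. Therefore $V=V'\cap\M_g$.

In general, we have shown that each irreducible component of $V$ is algebraic and meets $K$. The components form a locally finite family, so there are only finitely many, and $V$ is algebraic.
\end{proof}

\section{Proof of density in low dimensions}

We now prove Theorem \ref{thm:main}(2). Near any very thin surface, we find a closed subvariety of dimension $2g-2$ that consists entirely of very thin surfaces. Geometrically, it is a locus where a Prym variety has a fixed elliptic factor. The infinitesimal argument that produces these loci is the one used for Jacobians by Colombo--Pirola \cite{CP} and Izadi \cite{Izadi}.

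Let $\Sigma$ be the underlying surface, and let $p:\tilde\Sigma\to\Sigma$ be a connected unramified double cover. Let $H\subset H^1(\tilde\Sigma;\R)$ be the $(-1)$-eigenspace of the deck involution, which has dimension $2g-2$. Each $X\in\T_g$ gives a Hodge star $*_X$ on $H$ and a Hodge norm $\|v\|_X^2=\int v\wedge *_Xv$. The spaces $H_X^{1,0}=\{v+i*_Xv: v\in H\}$ form a holomorphic subbundle of $\T_g\times(H\otimes\C)$ of rank $g-1$. For $v,u\in H$ with $v\neq0$, put
\[
W(v,u)=\{X\in\T_g: *_Xv=u\}.
\]
The Hodge norms of $v$ and $u$ are constant on this set:
\begin{equation}\label{eq:const}
\|v\|_X^2=\|u\|_X^2=\int v\wedge u\qquad\text{for }X\in W(v,u).
\end{equation}

\begin{lemma}\label{lem:leaf}
Suppose $Y\in W(v,u)$.
\begin{enumerate}
\item $W(v,u)$ is a closed complex submanifold of dimension $2g-2$. Any given neighborhood of $Y$ meets $W(v,u')$ for all $u'$ close enough to $u$.
\item If $v$ and $u$ are rational, the image of $W(v,u)$ in $\M_g$ is an analytic subvariety of pure dimension $2g-2$.
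\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta_1,\dots,\beta_{g-1}$ be a local holomorphic frame of $H^{1,0}$. This subspace is Lagrangian, so $W(v,u)$ is locally the common zero set of the holomorphic functions
\[
G_j(X)=\int(v+iu)\wedge\beta_j(X).
\]
At $Y$, the class $v+iu$ is represented by a holomorphic form $\beta\neq0$. The products $\beta\beta_j$ are invariant under the involution, so they descend to holomorphic quadratic differentials on $Y$. By Rauch's variational formula \cite{Rauch}, the cotangent vector $dG_j$ at $Y$ is a non-zero constant times $\beta\beta_j$. These are linearly independent, so (1) follows from the implicit function theorem.

For (2), choose an integer $q\geq 1$ with $qv$ and $qu$ integral. A mapping class carries $W(v,u)$ to some $W(v',u')$, possibly for another double cover, with $qv',qu'$ integral and $\int v'\wedge u'=\int v\wedge u$. There are finitely many double covers, and Hodge norms are uniformly comparable over a compact subset of $\T_g$. So by (\ref{eq:const}), only finitely many distinct translates of $W(v,u)$ meet any compact set. Their union is thus a closed invariant analytic subset of $\T_g$, and it descends to $\M_g$.
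\end{proof}

Let $\sys(Y)$ be the length of the shortest closed geodesic on $Y$.

\begin{lemma}\label{lem:short}
For each $Y\in\T_g$ there are a double cover and a non-zero integral class $v\in H$ with $\|v\|_Y^2\le C\sys(Y)$, where $C$ depends only on $g$.
\end{lemma}

\begin{proof}
Let $\alpha$ be a shortest closed geodesic. It is simple, and every component of $\Sigma-\alpha$ has positive genus. So there is a class in $H^1(\Sigma;\mathbb Z/2)$ that vanishes on $\alpha$ and is non-zero on each of these components. In the associated double cover, $\alpha$ has two lifts $\alpha',\alpha''$, and each component of $\Sigma-\alpha$ has connected preimage.

If $\alpha$ is non-separating, then $[\alpha']$ and $[\alpha'']$ are linearly independent. If $\alpha$ is separating, then $[\alpha'']=-[\alpha']\ne0$. In both cases the Poincar\'e dual $v$ of $[\alpha']-[\alpha'']$ is a non-zero integral class in $H$.

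By the Collar Lemma, $\alpha$ has a collar of modulus $\mu\ge c(g)/\sys(Y)$. Take the differentials of the height functions, normalized to run from $0$ to $1$, on the two lifts of this collar. With suitable signs, they represent $v$ by a closed $L^2$ form of squared norm $2/\mu$. Since harmonic forms minimize the norm, $\|v\|_Y^2\le2/\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Let $Y_1,Y_2,\dots$ be a maximal $\epsilon/2$-separated subset of $\M_g$. By Mumford's compactness criterion, $\sys(Y_j)\to0$. Lift $Y_j$ to $\T_g$, and take $v_j$ from Lemma \ref{lem:short}. By Lemma \ref{lem:leaf}(1), there is an $X_j$ within $\epsilon/2$ of $Y_j$ such that $u_j=*_{X_j}v_j$ is rational and $\|v_j\|^2_{X_j}\le2C\sys(Y_j)$. Let $V_j\subset\M_g$ be the image of $W(v_j,u_j)$. It is an analytic subvariety of pure dimension $2g-2$.

Over a compact subset of $\M_g$, the Hodge norms of non-zero integral classes on double covers have a positive lower bound. By (\ref{eq:const}), every surface in $V_j$ has such a class of squared norm at most $2C\sys(Y_j)$. Hence each compact set meets only finitely many $V_j$.

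Take an irreducible component of $V_j$ through the image of $X_j$. If its dimension exceeds $d$, intersect it with a projective hyperplane that passes through this point and does not contain the component, and repeat. We obtain an irreducible analytic subvariety $V_j'\subset V_j$ of dimension $d$ through the image of $X_j$. The union of the $V_j'$ is locally finite, so it is an analytic subvariety of pure dimension $d$. It is $\epsilon$-dense.
\end{proof}

\section{Proof of the linear bound}

It remains to prove Theorem \ref{thm:rate}. Fix one ordered pants decomposition $\mathcal P=(\alpha_1,\dots,\alpha_N)$ of each topological type, with a choice of Fenchel--Nielsen coordinates. For $x\in[0,\infty)^N$, let $X_{\mathcal P}(x)\in\M_g$ be the surface with $\ell(\alpha_i)=e^{-2x_i}$ and zero twists. Given a map $f:\{1,\dots,N\}\to\{0,\dots,k\}$ taking each of the values $1,\dots,k$, we call
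\[
\big\{X_{\mathcal P}(y_{f(1)},\dots,y_{f(N)}) : 0=y_0\le y_1\le\dots\le y_k\big\}
\]
a \emph{sector of rank $k$}. There are finitely many sectors. They correspond to the cones of the barycentric subdivision of the Farb--Masur model of $\M_g$ \cite{FarbMasur}.

\begin{lemma}\label{lem:sectors}
Every algebraic subvariety of dimension $d$ is at finite Hausdorff distance from a union of sectors of rank at most $d$. Every sector of rank $k$ lies in a bounded neighborhood of an algebraic subvariety of dimension $k$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:rate} given Lemma \ref{lem:sectors}]
The finiteness statement is immediate. For the lower bound, let $r>0$ and take $Y=X_{\mathcal P}(x)$, with $x_i=(2i-1)r$ for $i\le d+1$ and $x_i=0$ otherwise. By Proposition \ref{prop:metric}(2),
\[
d_T(X_0,Y)\le(2d+1)r+O(1).
\]
Suppose that $X$ lies in a sector of rank at most $d$ and that $d_T(X,Y)<r$. By Proposition \ref{prop:metric}(1), for each $i\le d+1$ there is a simple closed geodesic on $X$ whose length $\ell$ satisfies
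\[
(2i-2)r<\tfrac12\log(1/\ell)<2ir .
\]
These $d+1$ lengths are distinct and less than $1$. Simple closed geodesics of length at most $1$ do not cross, so all of these curves belong to the pants decomposition defining $X$. But that decomposition has at most $d$ distinct lengths less than $1$, a contradiction. So $d_T(Y,V)\ge r-O(1)$ by the lemma. Taking $r=R/(2d+1)-O(1)$ gives the lower bound.

For sharpness, the lemma gives an algebraic $V$ of dimension $d$ that has all sectors of rank at most $d$ in a bounded neighborhood. Suppose $d_T(X_0,Y)\le R$. Applying Proposition \ref{prop:metric}(1) and (2) to a Bers pants decomposition of $Y$, we see that $Y$ is a bounded distance from some $X_{\mathcal P}(x)$ with $x\in[0,R]^N$. Put $r=R/(2d+1)$, and round each $x_i$ to the nearest of $0,2r,\dots,2dr$. This moves each coordinate by at most $r$, and gives a point in a sector of rank at most $d$. Hence $d_T(Y,V)\le r+O(1)$.
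\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sectors}]
We may assume $V$ is irreducible. Some finite cover of $\barM_g$ carries a family of stable curves \cite[Chapter XII]{ACG}. So by resolution of singularities, there is a family over a smooth projective variety of dimension $d$ that maps onto $\bar V$, such that the preimage of $\Delta$ is a normal crossings divisor. Cover this variety by finitely many small polydiscs, with coordinates scaled so that each is $\{|z_j|\le1/e\}$ and the preimage of $\Delta$ in it is $z_1\cdots z_s=0$, for some $0\leq s\le d$.

On one polydisc, the coordinate $t_i$ of a node of the central fiber vanishes only on $z_1\cdots z_s=0$. So it is a unit times a monomial in $z_1,\dots,z_s$. Let $A_i$ be the set of indices occurring in this monomial. Complete the pinching curves to a pants decomposition, and put $A_i=\emptyset$ for the added curves. With $y_j=\frac12\log\log(1/|z_j|)$, Proposition \ref{prop:metric}(3) gives
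\[
\tfrac12\log\frac1{\ell(\alpha_i)}=\max_{j\in A_i}y_j+O(1),
\]
where the maximum over the empty set is $0$. The vector $(y_1,\dots,y_s)$ ranges over all of $[0,\infty)^s$. Divide this orthant into cones according to the order of the coordinates. On each cone, each of these maxima is a fixed coordinate or $0$. So by Proposition \ref{prop:metric}(2), the corresponding part of $V$ is at finite Hausdorff distance from a sector of rank at most $s$. This proves the first statement.

Now take a sector of rank $k$, given by $\mathcal P$ and $f$. Choose an algebraic \'etale chart of the stack $\barM_g$ at the curve where $\mathcal P$ is pinched, on which the boundary branches are defined by regular functions $t_1,\dots,t_N$. After shrinking, $(t_1,\dots,t_N)$ is an \'etale map to $\C^N$. For a small $c>0$, the equations
\[
t_i=t_j\ \text{ when }f(i)=f(j),\qquad t_i=c\ \text{ when }f(i)=0
\]
define a variety of dimension $k$. Let $V$ be the intersection of $\M_g$ with the Zariski closure of its image. For any $0=y_0\le y_1\le\dots\le y_k$, the subvariety $V$ contains the surface near the center of the chart with $t_i=c^{\exp(2y_{f(i)})}$. By Proposition \ref{prop:metric}(3) and (2), this surface is a bounded distance from $X_{\mathcal P}(y_{f(1)},\dots,y_{f(N)})$.
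\end{proof}

\end{document}
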